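\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\dd}{{\rm d}}
\newcommand{\Sec}{{\rm sec}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Int}{{\rm int}\,}

\begin{document}

\title[Total curvature on Cartan-Hadamard manifolds]{The total curvature inequality fails on Cartan-Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C20, 53C42; Secondary 53C21, 58J60}

\keywords{Cartan-Hadamard manifold; total curvature; convex hypersurface; Morrey-Sobolev inequality; Monge-Amp\`ere operator}

\begin{abstract}
The sharp isoperimetric and Morrey-Sobolev inequalities in $\R^n$ have fully nonlinear counterparts, which involve the Gauss-Kronecker curvature and the Hessian determinant. We show that neither counterpart extends to Cartan-Hadamard manifolds, with any constant.

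$\bullet$ For every $n\geq 8$ there are smooth, closed, strictly convex hypersurfaces in $n$-dimensional Cartan-Hadamard manifolds whose {\it total curvature is arbitrarily small}. This gives a negative answer to the problem of Willmore-Saleemi and Gromov.

$\bullet$ For every $n\geq 3$, the {\it Morrey-Sobolev inequality with support-bound for the Monge-Amp\`ere operator} does not hold on Cartan-Hadamard manifolds with a constant depending only on $n$.
\end{abstract}

\maketitle

\section{Introduction and main results}

A basic question in geometric analysis, going back to Aubin \cite{Aubin}, is which sharp Euclidean inequalities remain true on Cartan-Hadamard manifolds, that is, on complete, simply connected Riemannian manifolds of non-positive sectional curvature. For first order inequalities, symmetrization reduces the question to the Euclidean isoperimetric inequality on such manifolds, known as the Cartan-Hadamard conjecture. In this way Krist\'aly \cite{Kristaly} obtained the sharp Morrey-Sobolev inequalities with support-bound and with $L^1$-bound, under the assumption that the conjecture holds. At that time it was known only for $n\leq 4$, by Weil \cite{Weil}, Kleiner \cite{Kleiner} and Croke \cite{Croke}. Recent preprints prove it in further dimensions, see Chen, Ghomi and Wang \cite{CGW1,CGW2}, and in all dimensions, see OpenAI \cite{OpenAI} and Agnoletto, Da Silva, Nardulli and Resende \cite{ADNR}.

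In this paper we settle the stronger comparison problem that has accompanied the Cartan-Hadamard conjecture, namely the one for {\it total curvature}. Let $(M,g)$ be an $n$-dimensional Cartan-Hadamard manifold. A {\it convex hypersurface} $\Gamma\subset M$ is the boundary of a compact convex set with non-empty interior. A smooth one is {\it strictly convex} if its principal curvatures are positive. The product of the principal curvatures is the Gauss-Kronecker curvature $GK$, and
$$\G(\Gamma)=\int_\Gamma GK\,\dd\sigma_g$$
is the total curvature of $\Gamma$. In $\R^n$ the Gauss map gives $\G(\Gamma)=n\omega_n$, where $\omega_n$ is the volume of the unit ball.\\

\noindent{\bf Total curvature problem in dimension $n$} (see Willmore and Saleemi \cite{WS}, Gromov \cite{BGS}, Ghomi and Spruck \cite{GS}). {\it Does every smooth convex hypersurface $\Gamma$ in an $n$-dimensional Cartan-Hadamard manifold satisfy
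\begin{equation}\label{TC}
\G(\Gamma)\geq n\omega_n\,?
\end{equation}}

\begin{remark}\rm
For $n=2,3$, inequality (\ref{TC}) follows from the Gauss-Bonnet theorem. Kleiner \cite{Kleiner} deduced the three-dimensional Cartan-Hadamard conjecture from it, and Ghomi and Spruck \cite{GS} showed that the same implication holds in every dimension. In higher dimensions, (\ref{TC}) holds for geodesic spheres \cite{GS}, and when the curvature of $M$ is constant near $\Gamma$, see Ghomi and Stavroulakis \cite{GSt}. Ghomi proved it when $M$ has nullity index at least $n-3$ \cite{Ghomi}, and when $\Gamma$ is small relative to the curvature scale of $M$ (see the account in \cite{Wheeler}). On the other hand, Dekster \cite{Dekster} showed that $\G$ need not be monotone under inclusion when $n\geq4$.
\end{remark}

We now state the two results of the paper.\\

\noindent (I) {\bf Failure of the total curvature inequality.} From dimension $8$ on, the right hand side of (\ref{TC}) cannot be replaced by any positive constant.

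\begin{theorem}\label{thm-1}
Let $n\geq 8$ and $\varepsilon>0$. There exist a smooth $n$-dimensional Cartan-Hadamard manifold $(M,g)$, with bounded sectional curvature $\Sec_g\leq -1$, and a smooth strictly convex hypersurface $\Gamma\subset M$ such that
$$\G(\Gamma)<\varepsilon.$$
\end{theorem}

In particular, the Chern-Lashof lower bound \cite{CL} for the total absolute curvature does not extend to Cartan-Hadamard manifolds. The same is true for the gradient image estimate $\int_\Omega\det\nabla^2u\geq\omega_n$, on which the Aleksandrov-Bakelman-Pucci proof of the isoperimetric inequality rests (see Cabr\'e \cite{Cabre}).

\begin{corollary}\label{cor-1}
Let $n\geq8$ and $\varepsilon>0$. There exist a bounded domain $\Omega$ with smooth strictly convex boundary in an $n$-dimensional Cartan-Hadamard manifold, and a convex function $u\in C^\infty(\overline\Omega)$, such that
$$u=0\ \text{ and }\ |\nabla u|=1\ \text{ on }\partial\Omega,\qquad \int_\Omega\det\nabla^2u\,\dd V_g<\varepsilon.$$
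\end{corollary}

\vspace{0.2cm}

\noindent (II) {\bf Failure of the Monge-Amp\`ere inequality with support-bound.} For $C>0$, consider on $(M,g)$ the Morrey-Sobolev type inequality
$$\|u\|_{L^\infty(M)}\leq C\,\Vol_g(\Omega)^{\frac1n}\left(\int_{\{\nabla^2u\geq0\}}\det\nabla^2u\,\dd V_g\right)^{\frac1n},\eqno{{\bf (MA)}_C}$$
required for all bounded, open, convex sets $\Omega\subset M$ and all non-positive $u\in C_0^\infty(\Omega)$. In $\R^n$ it holds with $C=C(n)$. This is Aleksandrov's maximum principle \cite[Lemma 9.2]{GT}, applied after a volume preserving affine map has put $\Omega$ in John's position.

\begin{theorem}\label{thm-2}
Let $n\geq3$. For every $C>0$ there exists a smooth $n$-dimensional Cartan-Hadamard manifold on which ${\bf (MA)}_C$ fails.
\end{theorem}

The proof of Theorem \ref{thm-1} starts from an explicit non-positively curved metric on the four-dimensional ball. Its distance spheres are Berger spheres $S$ with a large parameter $w$. Their total curvature has order $w^3$. On their horizontal planes, however, the ambient curvature has order $-w^2$, while the principal curvatures stay bounded. We spend this surplus of negative curvature on bending $S$ like a saddle into new, extremely thin dimensions, each much thinner than the one before. A normal vector can support the convex hull of $S$ only if it does so at each of these scales. Every new dimension therefore gains a factor of order $w^{-1}$, and the convex hull has total curvature $O(w^{7-n})$. The construction gives no counterexample for $4\leq n\leq 7$.\\

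{\it Organization of the paper.} Section \ref{sect-2} contains a completion procedure for negatively curved balls and an estimate for the total curvature of convex hulls. In Section \ref{sect-3} we carry out the construction and prove Theorem \ref{thm-1} and Corollary \ref{cor-1}. Theorem \ref{thm-2} is proved in Section \ref{sect-4}.

\section{Preliminaries}\label{sect-2}

Let $\Pi$ be a tangent $2$-plane with orthonormal basis $X,Y$. For a $2$-form $\omega$ we write $\omega(\Pi)^2=\omega(X,Y)^2$. For a symmetric bilinear form $L$, we denote by ${\rm tr}_\Pi L$ and $\det_\Pi L$ the trace and the determinant of its restriction to $\Pi$. If $\alpha$ is a $1$-form, then $\alpha^2=\alpha\otimes\alpha$. Under a conformal change of the metric one has
\begin{equation}\label{conformal}
e^{2f}\,\Sec_{e^{2f}g}(\Pi)=\Sec_g(\Pi)-{\rm tr}_\Pi\nabla^2f-|(\nabla f)^\perp|^2,
\end{equation}
where $\perp$ denotes the component orthogonal to $\Pi$, and the right hand side is computed in $g$.

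By a {\it cell} we mean a triple $(D,g,\psi)$, where $(D,g)$ is a compact, connected, smooth Riemannian manifold with boundary, of dimension at least $2$, and $\psi\in C^\infty(D)$, such that
$$\Sec_g<0\ \text{ and }\ \nabla^2\psi>0\ \text{ on }D,\qquad \psi<0\ \text{ in }\Int D,\qquad \psi=0\ \text{ on }\partial D.$$
Every critical point of $\psi$ is a non-degenerate local minimum. Hence $\dd\psi\neq0$ on $\partial D$, the function $\psi$ has exactly one critical point, and $D$ is a ball. The next statement is of a well known type; see Pigola and Veronelli \cite{PV} for general extension results.

\begin{proposition}\label{prop-completion}
Let $(D,g,\psi)$ be a cell and $c>0$. There is a metric $\hat g$ on $\Int D$, equal to $g$ on $\{\psi\leq -c\}$, such that $(\Int D,\hat g)$ is a Cartan-Hadamard manifold with curvature between two negative constants. The sublevel sets of $\psi$ are convex for $\hat g$.
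\end{proposition}

{\it Proof.} Let $\chi:(-\infty,0)\to\R$ be smooth, convex and non-decreasing, with $\chi=0$ on $(-\infty,-c]$ and $\chi(s)=a-\log(-s)$ near $0$, for some $a\in\R$. Put $f=\chi(\psi)$ and $\hat g=e^{2f}g$. This metric is complete, because the proper function $\log|\psi|$ has bounded $\hat g$-gradient. Since $f$ is convex, (\ref{conformal}) gives $\Sec_{\hat g}<0$. It also gives $\Sec_{\hat g}=-e^{-2a}|\nabla\psi|^2+O(|\psi|)$ near $\partial D$. Finally, if $v\neq0$ and $\dd\psi(v)=0$, then
$$\nabla^2_{\hat g}\psi(v,v)=\nabla^2\psi(v,v)+\chi'(\psi)|\nabla\psi|^2|v|^2>0.$$
Thus $\psi$ has no interior local maximum along a non-constant $\hat g$-geodesic. \hfill$\square$\\

Since $c$ is arbitrary and $\psi$ is convex for $g$, any two points $x,p\in\Int D$ are joined by exactly one $g$-geodesic $\gamma:[0,1]\to D$. It minimizes length among the curves in $\Int D$, and we write $\log_xp=\gamma'(0)$. The closed convex hull of a compact set $S\subset\Int D$ is therefore well defined. It lies in $\{\psi\leq\max_S\psi\}$, and it coincides with the closed convex hull for $\hat g$ when $c$ is small.

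Let $S$ be a smooth closed submanifold of a Cartan-Hadamard manifold, or of the interior of a cell, and let $K$ be its closed convex hull. For a vector $\nu$ in the normal bundle $\mathcal N$ of $S$, let $A_\nu=-\langle {\rm II},\nu\rangle$ be the corresponding shape operator. The closed set of {\it supporting normals} is
$$E=\{\nu\in\mathcal N_x:\ x\in S,\ \langle\nu,\log_xp\rangle\leq0\ \text{ for all }p\in K\}.$$
Expanding $\log_x$ to second order along curves in $S$, we see that
\begin{equation}\label{second-order}
A_\nu\geq0\quad\text{for every }\nu\in E.
\end{equation}

The total curvature of $K$ is carried by $E$. This principle is due to Kleiner \cite{Kleiner}; see also Ghomi and Spruck \cite{GS}. We prove the version that we need.

\begin{proposition}\label{prop-hull}
Let $S$ be a smooth closed submanifold of an $n$-dimensional Cartan-Hadamard manifold $(M,g)$, and let $E^1$ be the set of its supporting unit normals. For every $\delta>0$ there is a smooth strictly convex hypersurface $\Gamma\subset M$ with
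$$\G(\Gamma)<\int_{E^1}\det A_\nu\,\dd\nu\,\dd x+\delta.$$
Here $\dd x$ is the volume of $S$ and $\dd\nu$ is the volume of the unit normal spheres.
\end{proposition}

{\it Proof.} The distance $d_K$ to $K$ is convex, and the nearest point projection $P$ onto $K$ is $1$-Lipschitz, see \cite[II.2.4 and II.2.5]{BH}. Since $\nabla d_K^2(z)=-2\log_zP(z)$, the function $d_K^2$ is locally $C^{1,1}$. Thus $\Gamma_t=\{d_K=t\}$ is a convex $C^{1,1}$ hypersurface for every $t>0$.

Let $N$ be the outer unit normal of $\Gamma_1$, and put $\gamma_z(t)=\exp_z((t-1)N(z))$ for $z\in\Gamma_1$. Then $\gamma_z(0)=P(z)$, and for $t>0$ the map $z\mapsto\gamma_z(t)$ is bi-Lipschitz from $\Gamma_1$ onto $\Gamma_t$. At almost every $z$ the field $N$ is differentiable, with a symmetric and uniformly bounded derivative $A$. At such a point, let $J(t)$ be the normal Jacobi tensor along $\gamma_z$, written in a parallel frame, with $J(1)=I$ and $J'(1)=A$. For $t>0$, $J(t)$ is invertible and $J'(t)J(t)^{-1}\geq0$ is the shape operator of $\Gamma_t$. Therefore
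\begin{equation}\label{limit-G}
\lim_{t\to0^+}\G(\Gamma_t)=\lim_{t\to0^+}\int_{\Gamma_1}|\det J'(t)|\,\dd\sigma_g=\int_{\Gamma_1}|\det J'(0)|\,\dd\sigma_g.
\end{equation}

{\it Step 1: if $x=P(z)\notin S$, then $\det J'(0)=0$.} Assume that $J'(0)$ is invertible. Let $J_\eta$ be the Jacobi tensor with $J_\eta(1)=I$ and $J_\eta'(1)=A-\eta I$. For small $\eta$, the matrix $R_\eta=J_\eta(0)J_\eta'(0)^{-1}$ is symmetric, and $R_0=\lim_{t\to0^+}J(t)J'(t)^{-1}\geq0$. Put $Y=\partial_\eta J_\eta|_{\eta=0}$. The Wronskian $(J')^TY-J^TY'$ is constant in $t$ and equals $I$ at $t=1$. Using $(J')^TJ=J^TJ'$, we get
$$J'(0)^T\,\big(\partial_\eta R_\eta|_{\eta=0}\big)\,J'(0)=J'(0)^TY(0)-J(0)^TY'(0)=I.$$
Hence we may fix a small $\eta>0$ with $R_\eta>0$. In particular, $J_\eta(0)$ is invertible.

Let $\Sigma$ be a small piece of a smooth hypersurface through $z$, with normal $N_\Sigma(z)=N(z)$ and shape operator $A-\eta I$ at $z$. Then $d_K>1$ on $\Sigma\setminus\{z\}$. The map $\Theta(y,t)=\exp_y((t-1)N_\Sigma(y))$ is a local diffeomorphism at $(z,0)$. Let $\rho$ be the $t$-component of its inverse, defined near $x$. We have $|\nabla\rho|=1$, and the Hessian of $\rho$ at $x$ is $R_\eta^{-1}$ on $(\nabla\rho)^\perp$. So $e^\rho$ is convex on a small closed ball $B$ centered at $x$ and disjoint from $S$. Moreover, $d_K(\Theta(y,t))\geq d_K(y)-1+t$ for small $t$, and so $\rho<0$ on $(K\cap B)\setminus\{x\}$.

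Choose $c>0$ with $\rho<-c$ on $K\cap\partial B$, and let $O=\{p\in K\cap B:\rho(p)>-c\}$. This set is relatively open in $K$ and contains $x$. Also, $\rho=-c$ on its relative boundary. By the convexity of $e^\rho$, a geodesic with endpoints in $K\setminus O$ does not meet $O$. Thus $K\setminus O$ is a closed convex set containing $S$, which contradicts the definition of $K$.

{\it Step 2: the contribution of $S$.} The Lipschitz map $F(z)=\gamma_z'(0)$, with values in the unit tangent bundle, is injective, and it sends $Z=\{z\in\Gamma_1:P(z)\in S\}$ into $E^1$. Let $|\Phi|$ be the $(n-1)$-density on the unit tangent bundle given by the absolute value of the determinant of the vertical components. Then $F^*|\Phi|=|\det J'(0)|\,\dd\sigma_g$, while the restriction of $|\Phi|$ to the unit normal bundle of $S$ is $|\det A_\nu|\,\dd\nu\,\dd x$. By the area formula for $F|_Z$, Step 1, (\ref{second-order}) and (\ref{limit-G}),
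$$\lim_{t\to0^+}\G(\Gamma_t)\leq \mathcal I:=\int_{E^1}\det A_\nu\,\dd\nu\,\dd x.$$

{\it Step 3: smoothing.} Choose $0<t_1<t_2<1$ such that $\G(\Gamma_t)<\mathcal I+\delta$ on $[t_1,t_2]$. Put $u=d_K^2$, and fix a closed ball, with center $o$, which contains $\{d_K\leq1\}$. We mollify $u+d(o,\cdot)^2/k$ in finitely many charts and patch the results with a partition of unity. Since the function is $C^{1,1}$, the terms of the Hessian that contain derivatives of the partition tend uniformly to zero with the mollification parameter. We thus obtain smooth functions $u_k$ on the ball, with $\nabla^2u_k>0$, such that $u_k\to u$ in $C^1$ and $\nabla^2u_k\to\nabla^2u$ boundedly and almost everywhere.

Let $\zeta\geq0$ be a continuous function with integral $1$, supported in $(t_1^2,t_2^2)$. By the co-area formula,
$$\int\zeta(s)\,\G(\{u_k=s\})\,\dd s=\int\zeta(u_k)\,|\nabla u_k|^{2-n}\det\big(\nabla^2u_k|_{(\nabla u_k)^\perp}\big)\,\dd V_g.$$
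The right hand side converges to the same expression for $u$, which is less than $\mathcal I+\delta$. Hence, for large $k$, some level set $\Gamma=\{u_k=s\}$ has the required properties. \hfill$\square$

\section{Failure of the total curvature inequality}\label{sect-3}

Let $\sigma_1,\sigma_2,\sigma_3$ be the standard left-invariant orthonormal coframe of the unit sphere $\mathbb S^3$, so that $\dd\sigma_1=2\sigma_2\wedge\sigma_3$, and cyclically. On the open unit ball of $\R^4$, with $r=|x|$, we consider
\begin{equation}\label{metric}
g_*=\dd r^2+r^2(\sigma_1^2+\sigma_2^2)+r^2w^2\sigma_3^2,\qquad w=w(r)=(1-r^2)^{-\frac12}.
\end{equation}
The function $w$ satisfies
\begin{equation}\label{w-ident}
w^2-1=r^2w^2,\qquad w'=rw^3,\qquad (rw)'=w^3.
\end{equation}
In particular, $g_*$ is the sum of the Euclidean metric and $w^2(r^2\sigma_3)^2$. The form $r^2\sigma_3$ has linear coefficients in Cartesian coordinates, so $g_*$ is smooth at the origin. Away from the origin we use the orthonormal coframe
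$$\theta^0=\dd r,\qquad\theta^1=r\sigma_1,\qquad\theta^2=r\sigma_2,\qquad\theta^3=rw\sigma_3.$$
We write $\theta^{ij}=\theta^i\wedge\theta^j$, and $\Pi^{ij}$ for the value of $\theta^{ij}$ on a fixed $g_*$-orthonormal basis of a plane $\Pi$.

\begin{proposition}\label{prop-berger}
The metric $g_*$ has non-positive sectional curvature, namely
\begin{equation}\label{sec-berger}
\Sec_{g_*}(\Pi)=-3w^2\big(\Pi^{12}+w\Pi^{03}\big)^2.
\end{equation}
The sphere of radius $r$ has volume $2\pi^2r^3w$, and its principal curvatures, in the directions dual to $\theta^1,\theta^2,\theta^3$, are $1/r$, $1/r$, $w^2/r$. In particular, $\nabla^2r^2\geq2g_*$.
\end{proposition}

{\it Proof.} By (\ref{w-ident}), the structure equations $\dd\theta^i=-\omega^i_j\wedge\theta^j$ are solved by the skew-symmetric connection forms
$$\omega^1_0=\sigma_1,\qquad\omega^2_0=\sigma_2,\qquad\omega^3_0=w^3\sigma_3,$$
$$\omega^2_3=w\sigma_1,\qquad\omega^3_1=w\sigma_2,\qquad\omega^1_2=(2-w^2)\sigma_3.$$
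The first line gives the principal curvatures. The curvature forms $\Omega^i_j=\dd\omega^i_j+\omega^i_k\wedge\omega^k_j$ are
\begin{align*}
\Omega^0_1&=w^3\theta^{23},&\Omega^0_2&=w^3\theta^{31},&\Omega^0_3&=-3w^4\theta^{03}-2w^3\theta^{12},\\
\Omega^2_3&=w^3\theta^{01},&\Omega^3_1&=w^3\theta^{02},&\Omega^1_2&=-2w^3\theta^{03}-3w^2\theta^{12}.
\end{align*}
Consequently,
\begin{align*}
\Sec_{g_*}(\Pi)={}&2w^3\big(\Pi^{01}\Pi^{23}+\Pi^{02}\Pi^{31}\big)-4w^3\Pi^{03}\Pi^{12}\\
&-3w^4(\Pi^{03})^2-3w^2(\Pi^{12})^2.
\end{align*}
The Pl\"ucker relation $\Pi^{01}\Pi^{23}+\Pi^{02}\Pi^{31}+\Pi^{03}\Pi^{12}=0$ now gives (\ref{sec-berger}). \hfill$\square$\\

Let $m\geq0$ be an integer. We say that two smooth $1$-forms $\alpha,\beta$ on a cell $(D,g,\psi)$ satisfy condition ${\bf (R)}_m$ if
$$\Sec_g(\Pi)+m\,(\alpha\wedge\beta)(\Pi)^2<0\quad\text{for all tangent planes $\Pi$ of $D$}.\eqno{{\bf (R)}_m}$$
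This reserve of curvature will allow us to add $m$ dimensions.

\begin{proposition}\label{prop-start}
Let $m\geq1$ and $w_0\geq2$. There exist a four-dimensional cell $(D,g,\psi)$, forms $\alpha,\beta$ satisfying ${\bf (R)}_m$, and a three-sphere $S\subset\Int D$ with unit normal $N$ and volume at most $2\pi^2w_0$, with the following property. In an orthonormal frame of $S$,
$$A_N={\rm diag}(\kappa,\kappa,\kappa'),\qquad(\alpha^2-\beta^2)|_{TS}={\rm diag}(b,-b,0),$$
where $\kappa,\kappa',b$ are constants with
\begin{equation}\label{constants}
0<\kappa\leq2,\qquad0<\kappa'\leq2w_0^2,\qquad b\geq\frac{w_0}{2\sqrt m}.
\end{equation}
\end{proposition}

{\it Proof.} Let $r_0\in[\sqrt3/2,1)$ be given by $w(r_0)=w_0$, and fix $r_1\in(r_0,1)$. We take
$$D=\{r\leq r_1\},\qquad\psi=r^2-r_1^2,\qquad S=\{r=r_0\}.$$
For $\tau>0$, choose a smooth convex function $q=q(r)$, vanishing near $r=0$, with
$$0\leq q'\leq\tau,\qquad q''(r_0)>3w_0^4.$$
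Put $f=\tau r^2+q(r)$ and $g=e^{2f}g_*$. As $\tau\to0$, we have $g\to g_*$ in $C^1$. Hence $\nabla_g^2\psi>0$ for small $\tau$.

In the metric $g_*$ we have $\nabla^2f\geq2\tau g_*+q''\dd r^2$ and ${\rm tr}_\Pi\,\dd r^2\geq(\Pi^{03})^2$. By (\ref{conformal}) and (\ref{sec-berger}),
$$e^{2f}\,\Sec_g(\Pi)\leq-3w^2\big(\Pi^{12}+w\Pi^{03}\big)^2-q''(\Pi^{03})^2-4\tau.$$
So $(D,g,\psi)$ is a cell. On a neighborhood $U$ of $S$ we have $q''\geq3w^4$. There, the inequality $(s+t)^2\geq\frac12s^2-t^2$ yields
\begin{equation}\label{reserve}
e^{2f}\,\Sec_g(\Pi)\leq-\tfrac32w^2(\Pi^{12})^2-4\tau.
\end{equation}
Let $\chi\in C_0^\infty(U)$ satisfy $0\leq\chi\leq1$ and $\chi=1$ on $S$. Define
$$\alpha=\chi\Big(\frac{we^f}{\sqrt m}\Big)^{\frac12}\theta^1,\qquad\beta=\chi\Big(\frac{we^f}{\sqrt m}\Big)^{\frac12}\theta^2.$$
With respect to $g$, we have $m(\alpha\wedge\beta)(\Pi)^2=\chi^4e^{-2f}w^2(\Pi^{12})^2$. Thus (\ref{reserve}) gives ${\bf (R)}_m$.

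Finally, with $f$ and $f'$ evaluated at $r_0$, the volume of $S$ is $2\pi^2e^{3f}r_0^3w_0$, and for the outer normal $N$ we have
$$\kappa=e^{-f}\Big(\frac1{r_0}+f'\Big),\qquad\kappa'=e^{-f}\Big(\frac{w_0^2}{r_0}+f'\Big),\qquad b=\frac{e^{-f}w_0}{\sqrt m}.$$
The stated bounds hold when $\tau$ is small. \hfill$\square$\\

We now describe how to add one dimension. Let $(D,g,\psi)$ be a cell with forms $\alpha,\beta$. For $\eta\in(0,1)$ and large $\Lambda$, we consider on $D\times[-2\Lambda^{-2},2\Lambda^{-2}]$ the metric
\begin{equation}\label{thick}
G=\dd\xi^2+g_\xi,\qquad g_\xi=g+2\xi(\alpha^2-\beta^2)+\Lambda^2\xi^2(\alpha^2+\beta^2+\eta g).
\end{equation}
Put $t=\Lambda^2\xi\in[-2,2]$. The second fundamental form of the slice $D\times\{\xi\}$ is
\begin{equation}\label{L}
L=\tfrac12\partial_\xi g_\xi=(t+1)\alpha^2+(t-1)\beta^2+\eta tg.
\end{equation}
As a tensor on $D$, $L$ is bounded in every $C^k$ norm, uniformly in $t$ and $\Lambda$. Likewise, $g_\xi=g+O(\Lambda^{-2})$ in every $C^k$ norm on $D$. We identify $D$ with $D\times\{0\}$, and we pull back $\alpha,\beta,\psi$ by the projection onto $D$.

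\begin{proposition}\label{prop-thick}
Assume that $\alpha,\beta$ satisfy ${\bf (R)}_m$ with $m\geq1$. For every sufficiently small $\eta>0$ and all sufficiently large $\Lambda$ {\rm (}depending on $\eta${\rm )}, there is a cell $(D_\Lambda,G,\Psi)$ with
$$D\subset D_\Lambda\subset D\times[-2\Lambda^{-2},2\Lambda^{-2}],$$
on which $\alpha,\beta$ satisfy ${\bf (R)}_{m-1}$. The function $\Psi$ has the form
\begin{equation}\label{Psi}
\Psi=\psi+C_0\xi^2+\varphi(\Lambda^2\xi),
\end{equation}
where $C_0>0$ and $\varphi\geq0$ do not depend on $\Lambda$, $\varphi=0$ on $[-1,1]$, and $D_\Lambda=\{\Psi\leq0\}$.
\end{proposition}

{\it Proof.} In this proof, $c$ and $C$ denote positive constants independent of $\eta$ and $\Lambda$. By compactness, $\Sec_g+m(\alpha\wedge\beta)^2\leq-2c$.

First let $\Pi_0$ be a plane tangent to a slice. By (\ref{L}),
$$\det\nolimits_{\Pi_0}L\geq(t^2-1)(\alpha\wedge\beta)(\Pi_0)^2-C\eta\geq-(\alpha\wedge\beta)(\Pi_0)^2-C\eta.$$
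The Gauss equation reads $\Sec_G(\Pi_0)=\Sec_{g_\xi}(\Pi_0)-\det_{\Pi_0}L$. Hence, for small $\eta$ and large $\Lambda$,
\begin{equation}\label{tangential}
\Sec_G(\Pi_0)+(m-1)(\alpha\wedge\beta)(\Pi_0)^2\leq-c.
\end{equation}
An arbitrary plane $\Pi$ has an orthonormal basis of the form $X$, $\cos\vartheta\,Y+\sin\vartheta\,\partial_\xi$, where $X,Y$ are orthonormal and tangent to the slice. The Codazzi equation gives $|R_G(X,Y,X,\partial_\xi)|\leq C$. The Riccati equation gives
$$\Sec_G(X,\partial_\xi)=-\tfrac12\partial_\xi^2g_\xi(X,X)+|LX|^2\leq-\tfrac12\eta\Lambda^2+C.$$
Since $\alpha(\partial_\xi)=\beta(\partial_\xi)=0$, these estimates and (\ref{tangential}) imply that
\begin{align*}
&\Sec_G(\Pi)+(m-1)(\alpha\wedge\beta)(\Pi)^2\\
&\qquad\leq-c\cos^2\vartheta+2C|\sin\vartheta\cos\vartheta|-\big(\tfrac12\eta\Lambda^2-C\big)\sin^2\vartheta.
\end{align*}
For large $\Lambda$, this is negative for every $\vartheta$.

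It remains to construct $\Psi$. For a smooth function $v$ and vectors $X,Y$ tangent to a slice,
\begin{equation}\label{hessian}
\begin{split}
\nabla_G^2v(X,Y)&=\nabla^2_{g_\xi}v(X,Y)+v_\xi L(X,Y),\\
\nabla_G^2v(X,\partial_\xi)&=Xv_\xi-L(X,\nabla_{g_\xi}v),\qquad\nabla_G^2v(\partial_\xi,\partial_\xi)=v_{\xi\xi}.
\end{split}
\end{equation}
For $v=\psi+C_0\xi^2$, the first block is $\nabla_g^2\psi+O((1+C_0)\Lambda^{-2})$, the second is bounded independently of $C_0$, and the third equals $2C_0$. We can therefore fix $C_0$ so that this function has a positive definite Hessian for all large $\Lambda$.

Let $\varphi$ be smooth, even and convex, with $\varphi=0$ on $[-1,1]$ and $\varphi(2)>-\min\psi$. By (\ref{L}), $L\geq0$ for $t\geq1$ and $L\leq0$ for $t\leq-1$. Hence
$$\nabla_G^2\big(\varphi(\Lambda^2\xi)\big)=\Lambda^4\varphi''(t)\,\dd\xi^2+\Lambda^2\varphi'(t)L\geq0.$$
Thus the function (\ref{Psi}) satisfies $\nabla_G^2\Psi>0$. The set $D_\Lambda=\{\Psi\leq0\}$ lies in $\{|t|<2\}$. It is connected, since each of its points is joined to $D$ by a vertical segment inside it. After extending the data slightly across $\partial D$, we see that $0$ is a regular value of $\Psi$. Therefore $(D_\Lambda,G,\Psi)$ is a cell. \hfill$\square$\\

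Let $S\subset\Int D$ be a smooth closed submanifold, with normal bundle $\mathcal N$ and supporting normals $E$ in $D$. Its normal bundle in $D_\Lambda$ is $\mathcal N\times\R$, with a metric that does not depend on $\Lambda$. By (\ref{L}), its shape operators do not depend on $\Lambda$ either:
\begin{equation}\label{new-shape}
A_{\nu+y\partial_\xi}=A_\nu+y(\alpha^2-\beta^2)|_{TS},\qquad\nu\in\mathcal N,\ y\in\R.
\end{equation}
Let $E_\Lambda\subset\mathcal N\times\R$ be the set of supporting normals of $S$ in $D_\Lambda$. The next statement shows that the constraints coming from $D$ persist in $D_\Lambda$.

\begin{proposition}\label{prop-memory}
Fix $\eta$ as in Proposition {\rm\ref{prop-thick}}. For every finite Borel measure $\mu$ on $\mathcal N\times\R$,
$$\lim_{\Lambda\to\infty}\mu\big(E_\Lambda\setminus(E\times\R)\big)=0.$$
\end{proposition}

{\it Proof.} By dominated convergence, it suffices to prove the following. If $\Lambda_i\to\infty$, and a fixed normal vector $\nu+y\partial_\xi$ at $x\in S$ belongs to every $E_{\Lambda_i}$, then $\nu\in E$.

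We first show that geodesics converge. Let $\gamma_i=(c_i,\xi_i):[0,1]\to\Int D_{\Lambda_i}$ be geodesics whose endpoints converge to points $p,p'\in\Int D$. They are minimizing. Comparing them with paths made of two vertical segments and a curve in $D$, we see that their speeds are bounded. The geodesic equations of (\ref{thick}) are
$$\xi_i''=L(c_i',c_i'),\qquad\nabla^{g_\xi}_{c_i'}c_i'=-2\xi_i'\,Lc_i'.$$
Thus $\xi_i''$ is uniformly bounded. Since $\xi_i\to0$ uniformly, also $\xi_i'\to0$ uniformly. By the second equation, every subsequence of $c_i$ has a further subsequence which converges in $C^1$ to a $g$-geodesic from $p$ to $p'$. This geodesic $c$ is unique, so
\begin{equation}\label{C1}
\gamma_i\to(c,0)\quad\text{in }C^1([0,1]).
\end{equation}

Let $K$ and $K_i$ be the closed convex hulls of $S$ in $D$ and in $D_{\Lambda_i}$. Let $K_\infty\subset D$ be the set of limits of convergent sequences $p_i\in K_i$. This set is closed and contains $S$. It lies in $\{\psi\leq\max_S\psi\}$, because $\psi\leq\Psi\leq\max_S\psi$ on $K_i$. By (\ref{C1}), it is convex. Hence $K\subset K_\infty$.

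Given $p\in K$, choose $p_i\in K_i$ with $p_i\to p$, and let $\gamma_i$ be the geodesic of $D_{\Lambda_i}$ from $x$ to $p_i$. By assumption, $\langle\nu+y\partial_\xi,\gamma_i'(0)\rangle\leq0$. Passing to the limit by (\ref{C1}), we get $\langle\nu,\log_xp\rangle\leq0$. Therefore $\nu\in E$. \hfill$\square$\\

{\it Proof of Theorem \ref{thm-1}.} Put $m=n-4$, and fix $w_0\geq2$ and $\delta>0$. Let $D_0$ be the cell of Proposition \ref{prop-start}, with its forms $\alpha,\beta$ and its sphere $S$. We apply Proposition \ref{prop-thick} $m$ times. This gives cells
$$D_0\subset D_1\subset\dots\subset D_m,\qquad\dim D_j=4+j,$$
such that $\alpha,\beta$ satisfy ${\bf (R)}_{m-j}$ on $D_j$. The parameters $\Lambda_1,\dots,\Lambda_m$ will be chosen one after the other.

Whatever these parameters are, the normal bundle of $S$ in $D_j$ is $\mathcal N_j=S\times\R\times\R^j$. Its elements are the vectors $\nu=sN+y_1\partial_{\xi_1}+\dots+y_j\partial_{\xi_j}$. Put $Y_j=y_1+\dots+y_j$ and $Y_0=0$. By (\ref{new-shape}),
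\begin{equation}\label{shape-j}
A_\nu={\rm diag}\big(s\kappa+bY_j,\ s\kappa-bY_j,\ s\kappa'\big),\qquad\nu\in\mathcal N_j.
\end{equation}
Let $\pi_j:\mathcal N_m\to\mathcal N_j$ be the projection, and let $E_j\subset\mathcal N_j$ be the set of supporting normals of $S$ in $D_j$. The finite measure
$$\dd\mu=|\det A_\nu|\,e^{-\frac{|\nu|^2}2}\,\dd s\,\dd y\,\dd x\quad\text{on }\mathcal N_m$$
does not depend on the parameters. Once $D_{j-1}$ is constructed, we apply Proposition \ref{prop-memory} to the push-forward of $\mu$ under $\pi_j$, and we choose $\Lambda_j$ so large that
$$\mu\big(\pi_j^{-1}(E_j)\setminus\pi_{j-1}^{-1}(E_{j-1})\big)<\delta.$$
With $Q=\bigcap_{j=0}^m\pi_j^{-1}(E_j)$, it follows that
\begin{equation}\label{E-Q}
\mu(E_m)\leq\mu(Q)+m\delta.
\end{equation}

We now use (\ref{second-order}) in each of the cells $D_0,\dots,D_m$. By (\ref{shape-j}), every $\nu\in Q$ satisfies
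\begin{equation}\label{constraints}
s\geq0,\qquad|Y_j|\leq\frac{s\kappa}b\quad\text{for all }j=1,\dots,m,
\end{equation}
and therefore $0\leq\det A_\nu\leq s^3\kappa^2\kappa'$. The map $y\mapsto(Y_1,\dots,Y_m)$ preserves Lebesgue measure. So, for fixed $s\geq0$, the set of $y$ satisfying (\ref{constraints}) has measure $(2s\kappa/b)^m$. Using (\ref{constants}) and the bound for the volume of $S$, we obtain
\begin{equation}\label{Q}
\mu(Q)\leq2\pi^2w_0\cdot8w_0^2\cdot\Big(\frac{8\sqrt m}{w_0}\Big)^m\int_0^\infty s^{m+3}e^{-\frac{s^2}2}\,\dd s.
\end{equation}

The fibers of $E_m$ are cones in $\R^{m+1}$, and $\det A_\nu$ is homogeneous of degree $3$ in $\nu$. Polar coordinates give
$$\mu(E_m)=a_n\int_{E_m^1}\det A_\nu\,\dd\nu\,\dd x,\qquad a_n=\int_0^\infty s^{m+3}e^{-\frac{s^2}2}\,\dd s.$$
Let $(M,g)$ be the Cartan-Hadamard manifold obtained from $D_m$ by Proposition \ref{prop-completion}. We take $c$ so small that the metric is unchanged near the convex hull of $S$. Then $E_m$ is also the set of supporting normals of $S$ in $M$. By Proposition \ref{prop-hull}, (\ref{E-Q}) and (\ref{Q}), there is a smooth strictly convex hypersurface $\Gamma\subset M$ with
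$$\G(\Gamma)<16\pi^2\big(8\sqrt{n-4}\,\big)^{n-4}\,w_0^{7-n}+\Big(1+\frac m{a_n}\Big)\delta.$$
Since $n\geq8$, the right hand side is less than $\varepsilon$ when $w_0$ is large and $\delta$ is small. Finally, the curvature of $M$ lies between two negative constants and $\G$ is scale invariant. A rescaling therefore gives $\Sec_g\leq-1$. \hfill$\square$\\

{\it Proof of Corollary \ref{cor-1}.} Let $\Gamma=\partial K$ be given by Theorem \ref{thm-1}. The outer parallel hypersurfaces $\Gamma_t=\{d_K=t\}$ are smooth, and there is $\rho>0$ such that they are strictly convex with $\G(\Gamma_t)<\varepsilon$ for $0<t\leq\rho$. Let $h$ be a smooth convex function on $[0,\rho]$, constant near $0$, with $h(\rho)=0$ and $h'(\rho)=1$. On $\Omega=\{d_K<\rho\}$, the function $u=h(d_K)$ is smooth and convex, and it has the required boundary values. By the co-area formula,
$$\int_\Omega\det\nabla^2u\,\dd V_g=\int_0^\rho h''(t)\,h'(t)^{n-1}\,\G(\Gamma_t)\,\dd t\leq\frac\varepsilon n.$$
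This completes the proof. \hfill$\square$

\section{Failure of the Monge-Amp\`ere inequality with support-bound}\label{sect-4}

Here a single application of Proposition \ref{prop-thick} is enough. The volume of $D_\Lambda$ tends to zero. At the same time, the saddle shape of the slices bounds the slope of a function wherever its Hessian is non-negative.\\

{\it Proof of Theorem \ref{thm-2}.} Let $(D,g,\psi)$ be a closed unit ball in the hyperbolic space of dimension $n-1\geq2$, with center $o$ and $\psi=d(o,\cdot)^2-1$. Let $\alpha,\beta$ be small constant multiples of two coordinate differentials. They are pointwise linearly independent and satisfy ${\bf (R)}_1$.

We fix $\eta$ so small that Proposition \ref{prop-thick} applies and that, for $|t|\leq\frac12$, the form $L$ in (\ref{L}) has at every point an eigenvalue at least $c$ and an eigenvalue at most $-c$. Here and below, $c$ and $C_i$ are positive constants independent of $\Lambda$.

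Choose $v\in C_0^\infty(\Int D)$ with $0\leq v\leq1$ and $\max v=1$. Choose $\zeta\in C_0^\infty((-1,1))$ with $0\leq\zeta\leq\zeta(0)=1$, such that $\zeta''\leq0$ on $[-\frac12,\frac12]$ and $\zeta''\geq0$ elsewhere. Put
$$u(x,\xi)=-v(x)\,\zeta(\Lambda^2\xi).$$
By (\ref{Psi}), there is $c_1>0$ such that, for all large $\Lambda$, the support of $u$ lies in $\Omega_\Lambda=\{\Psi<-c_1\}$. By Proposition \ref{prop-completion}, $(\Omega_\Lambda,G)$ is a bounded, open, convex subset of an $n$-dimensional Cartan-Hadamard manifold $M_\Lambda$. Moreover,
\begin{equation}\label{small-volume}
\|u\|_{L^\infty(M_\Lambda)}=1,\qquad\Vol_G(\Omega_\Lambda)\leq C_1\Lambda^{-2}.
\end{equation}

Only the points where $\nabla_G^2u>0$ contribute to the integral in ${\bf (MA)}_C$. At such a point, (\ref{hessian}) gives $u_{\xi\xi}>0$, and so $|t|\leq\frac12$. It also gives
$$H:=\nabla^2_{g_\xi}u+u_\xi L>0.$$
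The first term of $H$ is bounded independently of $\Lambda$, and $L$ has eigenvalues of both signs, of size at least $c$. Therefore $|u_\xi|\leq C_2$, and hence $\det H\leq C_3$. Fischer's inequality for positive definite block matrices yields
$$\det\nabla_G^2u\leq u_{\xi\xi}\det H\leq C_3\,u_{\xi\xi}.$$
For fixed $x$, the function $\xi\mapsto u_\xi(x,\xi)$ is non-decreasing on $\{|t|\leq\frac12\}$. So the integral of $u_{\xi\xi}$ over the part of this interval where $|u_\xi|\leq C_2$ is at most $2C_2$. Integrating over $D$, we conclude that
$$\int_{\{\nabla_G^2u\geq0\}}\det\nabla_G^2u\,\dd V_G\leq C_4.$$
If ${\bf (MA)}_C$ holds on $M_\Lambda$, then this estimate and (\ref{small-volume}) give $1\leq C\,(C_1C_4\Lambda^{-2})^{1/n}$. This is false for large $\Lambda$. \hfill$\square$

\end{document}
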